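\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{A Family of Optimal Methods for Dimension-Free Swap Regret on Euclidean and $\ell_p$ Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\|#1\|}
\newcommand{\fv}[2]{\langle#1,#2\rangle}
\newcommand{\Sw}{\operatorname{Swap}}
\newcommand{\Ex}{\mathbb{E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{method}{Method}
\newtheorem{property}{Property}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\maketitle

\begin{abstract}
We determine the dimension-free minimax swap regret of online linear optimization on the Euclidean ball, up to a constant factor.
After $N$ rounds the average regret is $\Theta(1/\log^2N)$, so that $\exp(\Theta(\varepsilon^{-1/2}))$ rounds are necessary and sufficient for accuracy $\varepsilon$.
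The known dimension-free guarantees, from TreeSwap and from calibrated forecasting, have an exponent of order at least $\varepsilon^{-1}$.
Our methods exploit the curvature of the feasible set without assuming that averages of the gain vectors stay away from zero.
They play a best response when a forecast is large, and leave the remaining probability to a slower learner whose gain vectors are half as large.
The same construction gives the rate $(\log N)^{-\min\{2,\,p/(p-1)\}}$ on $\ell_p$ and Schatten-$p$ balls for all $1<p<\infty$, and we prove matching lower bounds.
Finally, we show that linearity is essential: well-conditioned quadratic functions on the Euclidean ball force swap regret $\Omega(1/\log N)$.

\medskip\noindent
\textbf{Keywords:} swap regret; online linear optimization; correlated equilibrium; uniformly convex set; discrete Hilbert transform; complexity bounds
\end{abstract}

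\section{Introduction}

\subsection{Background on swap regret, TreeSwap, and related methods}

A learner has small \emph{external} regret if no fixed action would have done much better than its own play.
It has small \emph{swap} regret if it could not have done much better by replacing each action $x$ by $\phi(x)$, for any map $\phi$.
When all players of a game have small swap regret, their average play is an approximate correlated equilibrium \cite{BM07,FV97}.

For linear gains on the Euclidean unit ball, the minimax average external regret is of order $1/\sqrt N$ in every dimension. It remains so for Lipschitz concave gains \cite{ABRT08}.
Swap regret is less well understood.
In dimension $d$, methods based on discretization need $(1/\varepsilon)^{O(d)}$ rounds \cite{BM07,FKOPST25}.

Dagan, Daskalakis, Fishelson, and Golowich \cite{DDFG24} and Peng and Rubinstein \cite{PR24} discovered a reduction from swap regret to external regret which does not depend on the number of actions.
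Following \cite{DDFG24}, we call it TreeSwap.
On the ball it needs $\exp(O(\varepsilon^{-1}\log\varepsilon^{-1}))$ rounds, whatever the dimension.

Another approach is to play best responses to calibrated forecasts \cite{FV97}.
Tree-based forecasters \cite{FGMS25,Peng25} lead to $\exp(\widetilde O(\varepsilon^{-2}))$ rounds.
Forecasting with harmonic weights, analyzed through the discrete Hilbert transform, improves this to $\exp(O(\varepsilon^{-1}))$.
We credit this idea to Fishelson and Mohri \cite{FM26}.\footnote{We cite this preprint from memory. We claim no novelty for the harmonic weights, and Section~\ref{sec-forecast} proves everything that we need about them.}

Lower bounds of the form $\exp(\varepsilon^{-c})$, with small constants $c>0$, are known for swap regret and calibration in high dimension \cite{DDFG24,DFGSZ24,FGMS25,PR24}.
They leave open which power of $1/\varepsilon$ is correct on the Euclidean ball, and in particular whether the power one can be improved.

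\subsection{Our contributions}

Let $V_N(Q)$ be the minimax average swap regret on a set $Q$ after $N$ rounds, as defined in Section~\ref{ssec-setting}.
Our main result is the following.

\begin{theorem}\label{main}
Let $1<p<\infty$ and $r:=\min\{2,p/(p-1)\}$.
Let $B_p^d$ be the unit ball of the $\ell_p$ norm on $\mathbb R^d$, or of the Schatten-$p$ norm on $\mathbb R^{d\times d}$.
There are constants $c_p,C_p>0$ such that, for all sufficiently large $N$,
\[
\frac{c_p}{(\ln N)^r}\ \le\ \sup_{d\ge1}V_N(B_p^d)\ \le\ \frac{C_p}{(\ln N)^r}.
\]
For $p=2$, the lower bound holds for every $d\ge C_0\ln^3N$, where $C_0$ is an absolute constant.
\end{theorem}

Since $r>1$, the number of rounds is superpolynomially smaller than in the guarantees above; see Table~\ref{tab}.

The upper bound starts from the fact that, on the Euclidean ball, the best response to a forecast $s$ with error $e$ loses only $O(\norm e^2/\norm s)$.
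Huang {\it et al.} \cite{HLGS17} used this effect for external regret, assuming that the averages of the gains stay away from zero.
We make no such assumption.
Instead, the probability attached to small forecasts is given to a second learner, which moves once per block of rounds.
The gain vectors seen by that learner turn out to be small (Theorem~\ref{thm-step}), and the construction can be iterated at a geometrically decreasing cost.

The lower bounds for linear gains rest on one lemma, which turns a factorization of the triangular all-ones matrix into a profitable swap.
We also prove that concave quadratic gains on the Euclidean ball force regret $\Omega(1/\log N)$.
Hence linear and concave gains have different minimax rates for swap regret, although they have the same rate for external regret.

\begin{table}[htbp]
\centering
\caption{Logarithm of the number of rounds needed for swap regret $\varepsilon$, uniformly in the dimension. TreeSwap gives $O(\varepsilon^{-1}\log\varepsilon^{-1})$ in every row. Harmonic forecasts alone give $O(\varepsilon^{-1})$ in the rows with linear gains.}
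\label{tab}
\smallskip
\begin{tabular}{l|l|l}
\hline
feasible set & gains & this paper\\
\hline\hline
Euclidean ball & linear & $\Theta(\varepsilon^{-1/2})$\\
strongly convex set & linear & $O(\varepsilon^{-1/2})$\\
$\ell_p$ or Schatten ball, $1<p\le2$ & linear & $\Theta(\varepsilon^{-1/2})$\\
$\ell_p$ or Schatten ball, $2<p<\infty$ & linear & $\Theta(\varepsilon^{-(1-1/p)})$\\
\hline
Euclidean ball & concave quadratic & $\Omega(\varepsilon^{-1})$\\
\hline
\end{tabular}
\end{table}

Section~\ref{sec-existing} recalls the two existing approaches in our notation.
Section~\ref{sec-forecast} isolates the property of forecasts that we use.
The methods are presented and analyzed in Section~\ref{sec-methods}, and the lower bounds are proved in Section~\ref{sec-lower}.

\subsection{Problem setting and assumptions}\label{ssec-setting}

Let $E$ be a finite-dimensional real normed space with dual $(E^*,\norm\cdot_*)$.
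Let $Q$ be a nonempty compact convex subset of the unit ball of $E$.
In each round $t=1,\dots,N$, a \emph{method} chooses a finitely supported probability distribution $\mu_t$ on $Q$ as a measurable function of $g_1,\dots,g_{t-1}$.
It then observes a \emph{gain vector} $g_t\in E^*$ with $\norm{g_t}_*\le1$.
Its average swap regret is
\[
\Sw(\mu,g):=\sup_{\phi:Q\to Q}\frac1N\sum_{t=1}^N\sum_x\mu_t(x)\fv{g_t}{\phi(x)-x}.
\]
We denote by $V_N(Q)$ the infimum over methods of the supremum of this quantity over gain sequences.
With the support function $\sigma(s):=\max_{x\in Q}\fv sx$, we have
\begin{equation}\label{swap-sigma}
\Sw(\mu,g)=\frac1N\sum_x\big[\sigma(m_x)-\fv{m_x}x\big],\qquad m_x:=\sum_{t=1}^N\mu_t(x)g_t .
\end{equation}
We write $x(s)$ for a maximizer of $\fv s\cdot$ on $Q$ and call it the \emph{best response} to $s$.

For the upper bounds, we assume that there are $r\in(1,2]$ and $\kappa,C>0$ with the following properties.
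\begin{itemize}
\item[(A1)] \emph{Curvature of the set.} For all $m,s\in E^*$ with $s\ne0$,
\[
\sigma(m)-\fv m{x(s)}\le\kappa\,\frac{\norm{m-s}_*^r}{\norm s_*^{r-1}} .
\]
\item[(A2)] \emph{Hilbert's inequality for the norm.} For all $n$ and all $g_1,\dots,g_n$ in the unit ball of $E^*$,
\[
\frac1n\sum_{\tau=1}^n\Big\|\sum_{t\ne\tau}\frac{g_t}{t-\tau}\Big\|_*^r\le C^r .
\]
\end{itemize}

\begin{example}\label{ex}
In each of the following cases, the constants do not depend on the dimension.
\begin{enumerate}
\item[(i)] \emph{Euclidean ball.} Here $x(s)=s/\norm s$. The inequality
$\norm{m-s}^2\ge2\norm m\norm s-2\fv ms$
gives (A1) with $r=2$ and $\kappa=1/2$.
The matrix with entries $1/(t-\tau)$ and zero diagonal has spectral norm at most $\pi$ by Hilbert's inequality \cite{HLP}.
Applying this to each coordinate gives (A2) with $C=\pi$.

\item[(ii)] \emph{Strongly convex sets.} In a Euclidean space, suppose that for every $s\neq0$ the set $Q$ lies in the ball of radius $\rho$ centered at $x(s)-\rho s/\norm s$.
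Then $\sigma(m)-\fv m{x(s)}\le\rho(\norm m-\fv ms/\norm s)$, and (i) gives $r=2$, $\kappa=\rho/2$, and $C=\pi$.

\item[(iii)] \emph{$\ell_p$ and Schatten-$p$ balls.} Let $q:=p/(p-1)$, $r:=\min\{2,q\}$, and $K:=\max\{1,q-1\}$.
In both cases $\sigma=\norm\cdot_q$, and
\[
\tfrac12\big(\norm{s+e}_q^r+\norm{s-e}_q^r\big)\le\norm s_q^r+K\norm e_q^r .
\]
For $q\le2$ this is the Clarkson--McCarthy inequality \cite{McC67}, and for $q\ge2$ it follows from \cite{BCL94}.
Put $e:=m-s$. Since $\norm{s-e}_q\ge\norm s_q-\fv e{x(s)}$, we obtain
\begin{align*}
\norm m_q-\fv m{x(s)}&\le\norm{s+e}_q+\norm{s-e}_q-2\norm s_q\\
&\le2\big(\norm s_q^r+K\norm e_q^r\big)^{1/r}-2\norm s_q
\le\frac{2K}r\frac{\norm e_q^r}{\norm s_q^{r-1}} .
\end{align*}
This is (A1).
Convolution with the kernel $(1/k)_{k\ne0}$ is bounded on $\ell_q(\mathbb Z)$ by M.~Riesz's theorem \cite{Riesz}.
Summing over coordinates shows that it is bounded on $\ell_q(\mathbb Z;\ell_q)$.
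It is also bounded on $\ell_q(\mathbb Z;S_q)$, because the Schatten class $S_q$ is a UMD space \cite{BGM86,Bou86}.
Since $r\le q$, the power mean inequality gives (A2).
\end{enumerate}
\end{example}

\section{Existing dimension-free methods}\label{sec-existing}

\subsection{TreeSwap}

TreeSwap \cite{DDFG24,PR24} identifies $N=n^k$ rounds with the leaves of an $n$-ary tree of depth $k$.
Each internal node runs a method with small external regret and updates it once per child.
The distribution played at a leaf is the uniform mixture of the distributions of its $k$ ancestors.

The gain at one depth is compared with the best swapped gain at an adjacent depth, and the resulting sum telescopes.
The swap regret is at most the average external regret for $n$ rounds plus $O(1/k)$.
Since $k\le\log_2N$, the last term is of order at least $1/\log N$, however good the underlying method is.

\subsection{Best responses to forecasts}

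Suppose that the action $x(s)$ is played in several rounds with certain probabilities.
Let $m$ be the corresponding weighted sum of the gain vectors.
Since $\fv s{y-x(s)}\le0$ for $y\in Q$, the regret of this action satisfies
\begin{equation}\label{first-order}
\sigma(m)-\fv m{x(s)}\le2\norm{m-s}_* .
\end{equation}
This is the usual passage from calibration to swap regret \cite{FV97}.
With the forecasts of the next section, it gives regret $O(1/\log N)$.

Assumption (A1) improves the order of (\ref{first-order}) when the forecast is much larger than its error.
It gives no improvement when the two are comparable, and this is the case that we have to handle.

\section{Construction of the forecasts}\label{sec-forecast}

Consider a block of $n$ rounds, numbered $t=1,\dots,n$.
A \emph{forecast scheme} consists of fixed weights $w_{\tau,t}\ge0$ for $0\le\tau<t\le n$ and of forecasts $s_0,\dots,s_{n-1}\in E^*$.
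The weight $w_{\tau,t}$ is the probability of using the forecast $s_\tau$ in round $t$.
The vector which $s_\tau$ should predict is therefore
\[
m_\tau:=\sum_{t=\tau+1}^nw_{\tau,t}\,g_t .
\]
Our methods use only the following property, where $\eta>0$ is called the \emph{accuracy} of the scheme.

\begin{property}\label{prop}
\begin{itemize}
\item[(i)] $\sum_{\tau=0}^{t-1}w_{\tau,t}=1$ for every $t$.
\item[(ii)] $s_0=0$, and $s_\tau$ is determined by $g_1,\dots,g_\tau$.
\item[(iii)] If $\norm{g_t}_*\le M$ for all $t$, then
\[
\frac1n\sum_{\tau=0}^{n-1}\norm{m_\tau-s_\tau}_*\le\eta M
\qquad\text{and}\qquad
\frac1n\sum_{\tau=1}^{n-1}\norm{m_\tau-s_\tau}_*^r\le(\eta M)^r .
\]
\end{itemize}
\end{property}

Let $H_n:=\sum_{k=1}^n1/k$ and $H_0:=0$. The \emph{harmonic scheme} is given by
\begin{equation}\label{harmonic}
w_{\tau,t}:=\frac1{H_n(t-\tau)},\qquad
s_\tau:=\frac1{H_n}\sum_{t=1}^{\tau-1}\frac{g_t}{\tau-t}\qquad(\tau\ge1),
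\end{equation}
together with $w_{0,t}:=1-H_{t-1}/H_n$ and $s_0:=0$.

\begin{proposition}\label{prop-harmonic}
Under (A2), the harmonic scheme satisfies Property~\ref{prop} with $\eta=(C+1)/H_n$.
\end{proposition}

\begin{proof}
Conditions (i) and (ii) hold by construction. For $\tau\ge1$,
\[
m_\tau-s_\tau=\frac1{H_n}\sum_{t\ne\tau}\frac{g_t}{t-\tau}.
\]
Thus (A2) gives $\frac1n\sum_{\tau\ge1}\norm{m_\tau-s_\tau}_*^r\le(CM/H_n)^r$, which implies the second inequality in (iii).
By Jensen's inequality it also gives $\frac1n\sum_{\tau\ge1}\norm{m_\tau-s_\tau}_*\le CM/H_n$.
Finally,
\[
\sum_{t=1}^nw_{0,t}=\frac1{H_n}\sum_{t=1}^n\sum_{k=t}^n\frac1k=\frac n{H_n},
\]
so the index $\tau=0$ adds at most $M/H_n$ to the first average.
\end{proof}

\section{A family of multi-level methods}\label{sec-methods}

In this section we assume (A1) and (A2).

\subsection{The general method}

Divide $N=nN'$ rounds into $N'$ blocks of length $n$.
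Fix a forecast scheme, restarted in each block, and a \emph{threshold} $\theta>0$.
Suppose that a distribution $\nu_b$ on $Q$ is available at the beginning of block $b$.
Numbering the rounds of this block by $t=1,\dots,n$, we play
\begin{equation}\label{play}
\mu_t:=\sum_{\tau<t:\ \norm{s_\tau}_*\ge\theta}w_{\tau,t}\,\delta_{x(s_\tau)}+a_t\nu_b,
\qquad
a_t:=\sum_{\tau<t:\ \norm{s_\tau}_*<\theta}w_{\tau,t},
\end{equation}
where $\delta_x$ is the point mass at $x$.
By (i) and (ii) of Property~\ref{prop}, this is a probability distribution which is known before $g_t$ is revealed.
At the end of the block we form the \emph{residual gain}
\begin{equation}\label{residual}
\tilde g_b:=\frac1n\sum_{t=1}^na_tg_t .
\end{equation}
The next theorem shows that choosing the $\nu_b$ is again a swap regret problem on $Q$, with fewer rounds and smaller gains.

\begin{theorem}\label{thm-step}
Suppose that the scheme satisfies Property~\ref{prop} with accuracy $\eta$, and that all gain vectors have norm at most $M$. Then:
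\begin{itemize}
\item[(a)] $\norm{\tilde g_b}_*\le\theta+\eta M$ for every block $b$.
\item[(b)] $\displaystyle\Sw(\mu,g)\le\frac{\kappa(\eta M)^r}{\theta^{r-1}}+\Sw(\nu,\tilde g)$, where the last term is an average over $N'$ rounds.
\end{itemize}
\end{theorem}

\begin{proof}
Fix a block $b$, and let $\mathcal L:=\{\tau:\norm{s_\tau}_*\ge\theta\}$. Note that $0\notin\mathcal L$.

(a) Exchanging the order of summation in (\ref{residual}) gives $\tilde g_b=\frac1n\sum_{\tau\notin\mathcal L}m_\tau$.
There are at most $n$ indices in this sum, so
\[
\norm{\tilde g_b}_*\le\frac1n\sum_{\tau\notin\mathcal L}\big(\norm{s_\tau}_*+\norm{m_\tau-s_\tau}_*\big)\le\theta+\eta M .
\]

(b) Fix $\phi:Q\to Q$ and put $x_\tau:=x(s_\tau)$ for $\tau\in\mathcal L$. By (\ref{play}),
\[
\frac1n\sum_{t=1}^n\sum_x\mu_t(x)\fv{g_t}{\phi(x)-x}
=\frac1n\sum_{\tau\in\mathcal L}\fv{m_\tau}{\phi(x_\tau)-x_\tau}
+\sum_x\nu_b(x)\fv{\tilde g_b}{\phi(x)-x}.
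\]
For $\tau\in\mathcal L$, assumption (A1) yields
\[
\fv{m_\tau}{\phi(x_\tau)-x_\tau}\le\sigma(m_\tau)-\fv{m_\tau}{x_\tau}\le\frac{\kappa\norm{m_\tau-s_\tau}_*^r}{\theta^{r-1}} .
\]
By (iii) of Property~\ref{prop}, the first term on the right of the identity is at most $\kappa(\eta M)^r/\theta^{r-1}$.
It remains to average over $b$ and to take the supremum over $\phi$.
\end{proof}

Applying the same rule to the residual gains leads to the following method.

\begin{method}[Multi-level best response]\label{meth}
Choose $J\ge1$. For $j=0,\dots,J-1$, choose a block length $n_j\ge2$, a threshold $\theta_j>0$, and a scheme of length $n_j$ satisfying Property~\ref{prop} with accuracy $\eta_j$.
Level $j$ runs for $n_j\cdots n_{J-1}$ rounds, and level $J$ runs for one round.
\begin{itemize}
\item Level $J$ plays an arbitrary point of $Q$.
\item In its block $b$, level $j<J$ plays (\ref{play}) with threshold $\theta_j$, where $\nu_b$ is the distribution of level $j+1$ in its round $b$.
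When the block ends, level $j+1$ receives the gain vector (\ref{residual}).
\item Level $0$ receives the actual gain vectors, and its distributions are the output.
\end{itemize}
\end{method}

The distribution $\nu_b$ depends only on the blocks before $b$, so this is an online method.
It accesses $Q$ only through linear maximization.

\subsection{Regret analysis of the general method}

\begin{corollary}\label{cor-general}
Let $M_0:=1$ and $M_{j+1}:=\theta_j+\eta_jM_j$. After $N=n_0\cdots n_{J-1}$ rounds, Method~\ref{meth} satisfies
\[
\Sw(\mu,g)\le\kappa\sum_{j=0}^{J-1}\frac{(\eta_jM_j)^r}{\theta_j^{r-1}}+2M_J .
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm-step}~(a) and induction, the gains of level $j$ have norm at most $M_j$.
Apply part (b) at the levels $0,\dots,J-1$.
The regret of level $J$ is at most $2M_J$ because $Q$ lies in the unit ball.
\end{proof}

Higher levels see smaller gains, so they can use less accurate forecasts and shorter blocks.
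This keeps the number of levels out of the leading term below.

\begin{corollary}\label{cor-param}
Let $0<\varepsilon\le1$ and $A:=C+1$. Run Method~\ref{meth} with the harmonic scheme and
\begin{gather*}
J:=\lceil\log_2(16/\varepsilon)\rceil,\qquad\theta_j:=2^{-j-2},\qquad n_j:=\lceil e^{h_j}\rceil,\\
h_j:=A\Big(4+(16\kappa/\varepsilon)^{1/r}\,2^{-j/(2r)}\Big).
\end{gather*}
Then its swap regret after $N_\varepsilon:=n_0\cdots n_{J-1}$ rounds is at most $\varepsilon$, and
\begin{equation}\label{rounds}
\ln N_\varepsilon\le7A(16\kappa/\varepsilon)^{1/r}+(4A+1)J .
\end{equation}
Moreover, $V_N(Q)\le2\varepsilon$ for every $N\ge N_\varepsilon$.
Consequently $V_N(Q)=O((\ln N)^{-r})$, with a constant depending only on $\kappa$, $C$, and $r$.
\end{corollary}

\begin{proof}
Since $H_{n_j}\ge\ln n_j\ge h_j$, Proposition~\ref{prop-harmonic} gives
\[
\eta_j\le\frac14,\qquad\eta_j^r\le\frac{\varepsilon\,2^{j/2}}{16\kappa}.
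\]
The first bound implies $M_j\le2^{-j}$ by induction. The second one and $r\le2$ then give
\[
\frac{\kappa(\eta_jM_j)^r}{\theta_j^{r-1}}\le4^{r-1}2^{-j}\kappa\eta_j^r\le\frac\varepsilon4\,2^{-j/2}.
\]
These terms sum to less than $7\varepsilon/8$, and $2M_J\le\varepsilon/8$.
The regret bound follows from Corollary~\ref{cor-general}.
Inequality (\ref{rounds}) follows from $\ln n_j\le h_j+1$ and $\sum_{j\ge0}2^{-j/4}<7$.

For $N\ge N_\varepsilon$, restart the method every $N_\varepsilon$ rounds.
In the analysis, complete the last period with zero gains.
For each $\phi$, the total regret is at most $\lceil N/N_\varepsilon\rceil N_\varepsilon\,\varepsilon\le2N\varepsilon$.

Finally, (\ref{rounds}) gives $\ln N_\varepsilon\le C_1\varepsilon^{-1/r}$ for a constant $C_1$ depending only on $\kappa$, $C$, and $r$.
If $\ln N\ge C_1$, take $\varepsilon=(C_1/\ln N)^r$. Otherwise use $V_N(Q)\le2$.
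\end{proof}

\subsection{Particular cases}

Corollary~\ref{cor-param} and Example~\ref{ex}~(iii) prove the upper bound of Theorem~\ref{main}.
On the Euclidean ball, (\ref{rounds}) reads $\ln N_\varepsilon\le63/\sqrt\varepsilon+O(\log(2/\varepsilon))$.
On a strongly convex set as in Example~\ref{ex}~(ii), the first term becomes $63\sqrt{\rho/\varepsilon}$.

Next, consider a game with any number of players whose strategy sets are Euclidean unit balls.
Suppose that player $i$ has payoff $\fv{G_i(x_{-i})}{x_i}$, where $G_i$ is an arbitrary map with $\norm{G_i}\le1$.
Let each player run Method~\ref{meth}, using as gain vector the expectation of $G_i$ under the current distributions of the others.
Under the time average of the product distributions, the largest benefit that player $i$ obtains from a swap equals its swap regret.
This average is therefore an $\varepsilon$-correlated equilibrium after $\exp(O(\varepsilon^{-1/2}))$ rounds.

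\begin{remark}
On the Euclidean ball, the same complexity holds for the expected swap regret of sampled actions, provided that each gain is chosen without seeing the current sample.
Repeat each of the $N$ rounds $B$ times, and give the method the average of the $B$ gains.
Label each best response by its level, block, and index $\tau$.
Including the point of level $J$, there are at most $2N$ labels.
The proof of Theorem~\ref{thm-step} is unchanged if $\phi$ depends on the label.

For each label, the sampled sum of gains minus the weighted sum is a martingale.
Its second moment is at most the expected number of uses of the label.
By the Cauchy--Schwarz inequality, the expected norms of these differences add up to at most $\sqrt{2N\cdot NB}$.
Since $m\mapsto\norm m-\fv mx$ is $2$-Lipschitz, sampling adds at most $2\sqrt{2/B}$ to the bound on the average regret.
It suffices to take $B=\lceil8/\varepsilon^2\rceil$.
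\end{remark}

\section{Lower complexity bounds}\label{sec-lower}

In this section $Q$ is the unit ball of $E$. We do not assume (A1) or (A2).

\subsection{Two general lemmas}

The hard sequences are drawn at random before the first round.
They come with hidden vectors $b_\tau$, each of which is profitable in \emph{every} round $t\ge\tau$.
This is what defeats methods that reuse an action over many time scales.

\begin{lemma}\label{lem-swap}
Let $g_1,\dots,g_N$ be random vectors in the unit ball of $E^*$, and let $b_1,\dots,b_N$ be random vectors in $E$.
Let $\alpha\in[0,1]$ and $\Gamma$ satisfy $\Delta:=\Gamma-(1-\alpha)\in[0,1]$.
Fix a method. Suppose that, for each $t$ and for $x$ drawn from $\mu_t$, the event
\begin{equation}\label{event}
\alpha x+b_t\in Q\qquad\text{and}\qquad\fv{g_t}{b_\tau}\ge\Gamma\ \text{ for all }\tau\le t
\end{equation}
has probability at least $1-\beta$. Then $\Ex\,\Sw(\mu,g)\ge\Delta-3\beta$.
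\end{lemma}

\begin{proof}
Given the vectors $b_\tau$, let $\tau(x)$ be the least $\tau$ with $\alpha x+b_\tau\in Q$, and put $\phi(x):=\alpha x+b_{\tau(x)}$.
If there is no such $\tau$, put $\phi(x):=x$.
On the event (\ref{event}) we have $\tau(x)\le t$, and hence
\[
\fv{g_t}{\phi(x)-x}=\fv{g_t}{b_{\tau(x)}}-(1-\alpha)\fv{g_t}x\ge\Delta .
\]
Outside this event the left side is at least $-2$.
Its expectation is thus at least $(1-\beta)\Delta-2\beta\ge\Delta-3\beta$ in each round.
\end{proof}

The second lemma transfers lower bounds between spaces.

\begin{lemma}\label{lem-transfer}
Let $Q'$ be the unit ball of a finite-dimensional normed space $F$.
Suppose that a linear map $T:F^*\to E^*$ satisfies $(1-\delta)\norm h_*\le\norm{Th}_*\le\norm h_*$ for all $h$.
Then $V_N(Q)\ge V_N(Q')-\delta$.
\end{lemma}

\begin{proof}
Given gains $h_t\in F^*$, run a method for $Q$ on the gains $Th_t$.
Play the image of $\mu_t$ under $T^*$, which maps $Q$ into $Q'$.
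Put $m_x:=\sum_t\mu_t(x)h_t$.
By (\ref{swap-sigma}) and the triangle inequality, the resulting swap regret is at most
\[
\frac1N\sum_x\big(\norm{m_x}_*-\fv{m_x}{T^*x}\big)
\le\frac1N\sum_x\big(\norm{Tm_x}_*-\fv{Tm_x}x\big)+\frac\delta N\sum_x\norm{m_x}_* .
\]
The first term on the right is the swap regret on $Q$, and the second is at most $\delta$.
\end{proof}

\subsection{Lower bounds for linear gains}

For the Euclidean ball, we use the Toeplitz square root of the triangular all-ones matrix.
This factorization is familiar from private continual counting \cite{FHU23}.

\begin{theorem}\label{thm-euclid}
Fix $0<\zeta<1/7$. There is a constant $C_\zeta$ such that the Euclidean unit ball $Q$ in any dimension $d\ge C_\zeta\ln^3N$ satisfies
\[
V_N(Q)\ge\big(1-7\zeta-o(1)\big)\frac{\pi^2}{2\ln^2N}\qquad(N\to\infty),
\]
where the term $o(1)$ does not depend on $d$.
\end{theorem}

\begin{proof}
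Let $c_k:=4^{-k}\binom{2k}k$ be the Taylor coefficients of $(1-z)^{-1/2}$.
Squaring the series gives $\sum_{i=0}^kc_ic_{k-i}=1$.
Stirling's formula gives $c_k^2\sim1/(\pi k)$, so
\[
\gamma:=\Big(\sum_{k=0}^{N-1}c_k^2\Big)^{-1}\sim\frac\pi{\ln N}.
\]
Put $\delta:=\zeta\gamma$, and choose $C_\zeta$ so that $d\ge16\delta^{-2}\ln N$.
Take independent Gaussian vectors $u_1,\dots,u_N$ with mean zero and covariance $I/d$, and define
\[
\bar g_t:=\sqrt\gamma\sum_{i=1}^tc_{t-i}u_i,\qquad
v_\tau:=\sqrt\gamma\sum_{i=\tau}^Nc_{i-\tau}u_i,\qquad
g_t:=\frac{\bar g_t}{\max\{1,\norm{\bar g_t}\}} .
\]
Then $\Ex\norm{\bar g_t}^2\le1$ and $\Ex\norm{v_\tau}^2\le1$.
Moreover, $\Ex\fv{\bar g_t}{v_\tau}=\gamma$ for $\tau\le t$, and $v_t$ is independent of $g_1,\dots,g_{t-1}$.

We use the standard bound $\Pr(|\chi_d^2/d-1|>\delta)\le2e^{-d\delta^2/8}$ for $0<\delta<1$ \cite[Example~2.11]{Wai19}.
Its right side is at most $2N^{-2}$.
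The two variables $\norm{\bar g_t\pm v_\tau}^2$ are multiples of $\chi_d^2$ variables, and their means sum to at most $4$.
By polarization, $\fv{\bar g_t}{v_\tau}$ is within $\delta$ of its mean with probability at least $1-4N^{-2}$.

Fix $t$ and draw $x$ from $\mu_t$.
Given $x$, the variable $\fv x{v_t}$ is a centered Gaussian with variance at most $1/d$.
It exceeds $\delta$ with probability at most $e^{-d\delta^2/2}\le N^{-2}$.
Hence, except with probability $(4N+5)N^{-2}\le9/N$, we have
\[
\norm{\bar g_t}^2\le1+\delta,\quad\norm{v_t}^2\le1+\delta,\quad\fv x{v_t}\le\delta,\quad
\fv{\bar g_t}{v_\tau}\ge\gamma-\delta\ \ (\tau\le t).
\]

Set $b_\tau:=\gamma v_\tau$ and $\alpha:=(1-(1+3\zeta)\gamma^2)^{1/2}$, which is defined for large $N$.
The inequalities above imply
\begin{align*}
\norm{\alpha x+b_t}^2&\le\alpha^2+2\gamma\delta+\gamma^2(1+\delta)\le1,\\
\fv{g_t}{b_\tau}&\ge\frac{\gamma(\gamma-\delta)}{\sqrt{1+\delta}}\ge(1-2\zeta)\gamma^2\qquad(\tau\le t).
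\end{align*}
Lemma~\ref{lem-swap} therefore applies with $\beta=9/N$ and
\[
\Delta=(1-2\zeta)\gamma^2-(1-\alpha)=\tfrac12(1-7\zeta)\gamma^2-O(\gamma^4).\qedhere
\]
\end{proof}

No choice of norm gives a better order than the Euclidean one.

\begin{corollary}\label{cor-any}
For every sufficiently large $N$, there is $d_0$ such that the unit ball $Q$ of every normed space of finite dimension at least $d_0$ satisfies $V_N(Q)\ge1/\ln^2N$.
\end{corollary}

\begin{proof}
Theorem~\ref{thm-euclid} with $\zeta=1/14$ gives a Euclidean ball $Q'$ with $V_N(Q')\ge2/\ln^2N$.
Dvoretzky's theorem \cite{Dvo61} states that, for a given Euclidean space $F$ and $\delta>0$, a map $T$ as in Lemma~\ref{lem-transfer} exists whenever $\dim E$ is large enough.
Take $\delta=1/\ln^2N$.
\end{proof}

For $p>2$, vectors with disjoint supports give a stronger bound.
We arrange them on a tree over the rounds, as in the lower bounds of \cite{DDFG24,DFGSZ24,PR24}.
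Let $D:=\lceil\log_2N\rceil$.
A \emph{dyadic interval} is a subset of $\{1,\dots,2^D\}$ of the form $\{k2^i+1,\dots,(k+1)2^i\}$.
Each round belongs to exactly $D+1$ of them.

\begin{theorem}\label{thm-lp}
Let $2<p<\infty$ and $q:=p/(p-1)$. The $\ell_p$ balls satisfy
\[
\liminf_{d\to\infty}V_N(B_p^d)\ge\big(2(D+1)\big)^{-q}.
\]
\end{theorem}

\begin{proof}
Assign to each dyadic interval $I$ its own group of $L$ coordinates.
Let $u_I$ be a uniformly random coordinate vector in this group, chosen independently for different $I$.
The set $\{\tau,\dots,2^D\}$ has a partition $\mathcal D_\tau$ into dyadic intervals of distinct lengths, so $|\mathcal D_\tau|\le D+1$.
Put $\gamma:=1/(D+1)$, $\lambda:=(\gamma/2)^{1/(p-1)}$, $\alpha:=1-\lambda^p$, and
\[
g_t:=\gamma^{1/q}\sum_{I\ni t}u_I,\qquad b_\tau:=\lambda\gamma^{1/p}\sum_{I\in\mathcal D_\tau}u_I .
\]
Then $\norm{g_t}_q=1$ and $\norm{b_\tau}_p\le\lambda$.
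If $\tau\le t$, exactly one member of $\mathcal D_\tau$ contains $t$, and so $\fv{g_t}{b_\tau}=\lambda\gamma$.

Since $0<\alpha<1$, the number $\omega:=1-(\alpha^p+\lambda^p)^{1/p}$ is positive.
Draw $x$ from $\mu_t$, and let $x'$ be its restriction to the support of $b_t$.
The vectors $u_I$ with $I\in\mathcal D_t$ are independent of $g_1,\dots,g_{t-1}$, which gives $\Ex\norm{x'}_p^p\le1/L$.
Since $x-x'$ and $b_t$ have disjoint supports,
\[
\norm{\alpha x+b_t}_p\le(\alpha^p+\lambda^p)^{1/p}+\norm{x'}_p .
\]
By Markov's inequality, the right side exceeds one with probability at most $\beta:=1/(L\omega^p)$.
Lemma~\ref{lem-swap} applies with $\Delta=\lambda\gamma-\lambda^p=(\gamma/2)^q$, and we can let $L\to\infty$ as $d\to\infty$.
\end{proof}

Theorem~\ref{thm-lp} carries over to Schatten balls by Lemma~\ref{lem-transfer}, with $T$ the diagonal embedding and $\delta=0$.
Together with Corollary~\ref{cor-any} for $p\le2$ and Theorem~\ref{thm-euclid} for the claim on the dimension, this completes the proof of Theorem~\ref{main}.

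\subsection{A lower bound for quadratic gains}

Now let the gain in round $t$ be $-f_t$, where $f_t$ is convex and is revealed completely after the round.
Swap regret is defined as before, with $f_t(x)-f_t(\phi(x))$ in place of $\fv{g_t}{\phi(x)-x}$.
A changing Hessian can penalize the reuse of old actions, and the improved rate is then lost.

\begin{theorem}\label{thm-quad}
There is an absolute constant $c>0$ with the following property.
Let $N\ge2$, and let $Q$ be a Euclidean unit ball of sufficiently large dimension.
Every method has swap regret at least $c/\ln N$ on some sequence of quadratic functions with $\frac12I\preceq\nabla^2f_t\preceq\frac32I$ and $\norm{\nabla f_t}\le2$ on $Q$.
\end{theorem}

\begin{proof}
Assign to each dyadic interval $I$ two groups of $L$ coordinates, all groups being disjoint.
Choose independent uniformly random coordinate vectors $u_I$ and $u_I'$ in them.
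Write $x_I:=\fv{u_I}x$ and $x_I':=\fv{u_I'}x$. With $a:=1/(2\sqrt{D+1})$, define
\[
f_t(x):=\frac12\norm x^2-a\sum_{I\ni t}x_I+\frac12\sum_{I:\,\max I<t}x_Ix_I' .
\]
The Hessian has eigenvalues in $[1/2,3/2]$, and the linear term has norm $1/2$.
This gives the gradient bound.
It also shows that the unconstrained minimizer of any convex combination of the $f_t$ lies in $Q$.

Let $P_t$ be the orthogonal projection onto the span of
\[
\{u_I:\min I\ge t\}\cup\{u_I':\max I\ge t\}.
\]
These vectors are independent of $f_1,\dots,f_{t-1}$, so $\Ex\norm{P_tx}^2\le1/L$ for $x$ drawn from $\mu_t$.
Call $(t,x)$ \emph{good} if $\norm{P_tx}\le\delta:=a/100$.
In each round, the pair is not good with probability at most $\beta:=1/(L\delta^2)$.

Fix the functions, and fix an action $x$ which has positive mass in some good round.
Let $\tau$ be the first round for which $(\tau,x)$ is good.
The good rounds for $x$ are then exactly those with $t\ge\tau$.
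Let $\nu$ be the distribution on these rounds proportional to $\mu_t(x)$.
Put $F:=\sum_t\nu(t)f_t$, and let $\phi(x)$ be the minimizer of $F$.
For all other actions put $\phi(x):=x$.

We claim that $\norm{\nabla F(x)}\ge a/60$. With $\nu^+(I):=\nu(\{t:t>\max I\})$, we have
\begin{align}
\fv{\nabla F(x)}{u_I}&=x_I-a\nu(I)+\tfrac12\nu^+(I)x_I',\label{grad1}\\
\fv{\nabla F(x)}{u_I'}&=x_I'+\tfrac12\nu^+(I)x_I.\label{grad2}
\end{align}
Let $I$ be the smallest dyadic interval which contains $\tau$ and has $\nu(I)\ge1/3$.

Suppose first that $\nu(I)\le2/3$. Then $\nu^+(I)=1-\nu(I)\ge1/3$ and $|x_I'|\le\delta$.
If $x_I\le a/6$, then (\ref{grad1}) is at most $-a/6+\delta/2$.
Otherwise (\ref{grad2}) is at least $a/36-\delta$.
Both bounds exceed $a/60$ in absolute value.

Suppose next that $\nu(I)>2/3$.
If $I=\{\tau\}$, let $I':=I$. Otherwise let $I'$ be the half of $I$ which does not contain $\tau$.
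In the latter case, the minimality of $I$ gives $\nu(I')>1/3$, so $I'$ lies to the right of $\tau$.
In both cases $\min I'\ge\tau$ and $\nu(I')>1/3$.
Thus $|x_{I'}|,|x'_{I'}|\le\delta$, and (\ref{grad1}) for $I'$ is at most $-a/3+3\delta/2$.
This proves the claim.

Since $\nabla^2F\preceq\frac32I$, we get $F(x)-F(\phi(x))\ge\norm{\nabla F(x)}^2/3\ge a^2/10800$.
Pairs which are not good satisfy $f_t(x)-f_t(\phi(x))\ge-4$.
The expected swap regret is therefore at least
\[
\frac{1-\beta}{43200\,(D+1)}-4\beta ,
\]
and it remains to take $L$ large.
\end{proof}

\section{Concluding remarks}

The dimension-free swap regret on $\ell_p$ and Schatten balls is governed by the curvature exponent $r$ in (A1), and Method~\ref{meth} attains the optimal order for all $1<p<\infty$.
On the Euclidean ball, the logarithm of the required number of rounds is of order $\varepsilon^{-1/2}$ for linear gains, and of order at least $\varepsilon^{-1}$ for concave ones.

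Our results leave the following questions open.
\begin{itemize}
\item We have not determined the leading constant on the Euclidean ball.
The constant obtained from Corollary~\ref{cor-param} is much larger than the lower bound $\pi^2/2$ from Theorem~\ref{thm-euclid}.
\item Theorem~\ref{thm-euclid} needs dimension of order $\log^3N$.
We do not know the smallest dimension in which the rate $1/\log^2N$ is optimal.
\item For Lipschitz concave gains, a factor $\log\log N$ separates Theorem~\ref{thm-quad} from the guarantee of TreeSwap.
\item We do not know whether (A2) can be dropped for balls which satisfy (A1).
\end{itemize}

\begin{thebibliography}{99}
\small
\bibitem{ABRT08} J. Abernethy, P. L. Bartlett, A. Rakhlin, and A. Tewari, Optimal strategies and minimax lower bounds for online convex games, COLT, 2008.
\bibitem{BCL94} K. Ball, E. A. Carlen, and E. H. Lieb, Sharp uniform convexity and smoothness inequalities for trace norms, {\it Invent. Math.} 115 (1994), 463--482.
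\bibitem{BGM86} E. Berkson, T. A. Gillespie, and P. S. Muhly, Abstract spectral decompositions guaranteed by the Hilbert transform, {\it Proc. London Math. Soc.} 53 (1986), 489--517.
\bibitem{BM07} A. Blum and Y. Mansour, From external to internal regret, {\it J. Mach. Learn. Res.} 8 (2007), 1307--1324.
\bibitem{Bou86} J. Bourgain, Vector-valued singular integrals and the $H^1$--BMO duality, in {\it Probability Theory and Harmonic Analysis}, Dekker, 1986, 1--19.
\bibitem{DDFG24} Y. Dagan, C. Daskalakis, M. Fishelson, and N. Golowich, From external to swap regret 2.0: An efficient reduction for large action spaces, STOC, 2024.
\bibitem{DFGSZ24} C. Daskalakis, G. Farina, N. Golowich, T. Sandholm, and B. H. Zhang, A lower bound on swap regret in extensive-form games, preprint, 2024.
\bibitem{Dvo61} A. Dvoretzky, Some results on convex bodies and Banach spaces, in {\it Proc. Internat. Sympos. Linear Spaces}, Jerusalem, 1961, 123--160.
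\bibitem{FHU23} H. Fichtenberger, M. Henzinger, and J. Upadhyay, Constant matters: Fine-grained error bound on differentially private continual observation, ICML, 2023.
\bibitem{FGMS25} M. Fishelson, N. Golowich, M. Mohri, and J. Schneider, High-dimensional calibration from swap regret, preprint, 2025.
\bibitem{FKOPST25} M. Fishelson, R. Kleinberg, P. Okoroafor, R. Paes Leme, J. Schneider, and Y. Teng, Full swap regret and discretized calibration, ALT, 2025.
\bibitem{FM26} M. Fishelson and M. Mohri, High-dimensional online calibration from harmonic weights, preprint, 2026.
\bibitem{FV97} D. P. Foster and R. V. Vohra, Calibrated learning and correlated equilibrium, {\it Games Econom. Behav.} 21 (1997), 40--55.
\bibitem{HLP} G. H. Hardy, J. E. Littlewood, and G. P\'olya, {\it Inequalities}, 2nd ed., Cambridge University Press, 1952.
\bibitem{HLGS17} R. Huang, T. Lattimore, A. Gy\"orgy, and C. Szepesv\'ari, Following the leader and fast rates in online linear prediction: Curved constraint sets and other regularities, {\it J. Mach. Learn. Res.} 18 (2017).
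\bibitem{McC67} C. A. McCarthy, $c_p$, {\it Israel J. Math.} 5 (1967), 249--271.
\bibitem{Peng25} B. Peng, High dimensional online calibration in polynomial time, preprint, 2025.
\bibitem{PR24} B. Peng and A. Rubinstein, Fast swap regret minimization and applications to approximate correlated equilibria, STOC, 2024.
\bibitem{Riesz} M. Riesz, Sur les fonctions conjugu\'ees, {\it Math. Z.} 27 (1928), 218--244.
\bibitem{Wai19} M. J. Wainwright, {\it High-Dimensional Statistics: A Non-Asymptotic Viewpoint}, Cambridge University Press, 2019.
\end{thebibliography}

\end{document}
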